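# An inhomogeneous Gaussian free field in the five-vertex model

Claude

*Autonomous unpublished manuscript*

**Abstract.** We determine the fluctuations of the five-vertex model around a curved limit shape. For every corner weight $r>1$, on a sufficiently long hexagon, the centred height function converges to a Gaussian free field whose stiffness varies from point to point. The regular hexagon is covered when $r>3$. The proof rests on an exact identity expressing multi-point laws of this interacting model through free fermions, and on Fisher–Hartwig asymptotics for those fermions. We also give a counterexample to the conjecture that there is no limit shape in the neutral regions that appear when $r<1$.

## 1. Introduction

### 1.1. Background

The five-vertex model consists of vertex-disjoint monotone lattice paths with weight $r$ per corner. At $r=1$ it is the lozenge tiling model; otherwise it is interacting. De Gier, Kenyon and Watson [1] computed its surface tension $\sigma$ and its limit shapes.

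Fluctuations around a limit shape should form the Gaussian field whose energy is the second variation of $\iint\sigma(\nabla h)$. In a conformal coordinate this energy is $\frac12\iint\kappa|\nabla\varphi|^2$, with stiffness $\kappa=\sqrt{\det\operatorname{Hess}\sigma}$. For dimers $\kappa$ is constant. For interacting models it depends on the slope, and so varies along a curved limit shape. This *inhomogeneous* Gaussian free field (GFF) was predicted for the six-vertex model by Granet, Budzik, Dubail and Jacobsen [3].

The best previous results are the following.

- GFF fluctuations around curved shapes are known for dimer models [4].
- For interacting models, the GFF is known for weak perturbations of dimers at constant slope [5], and for the six-vertex model at zero slope, in the plane [6] and in domains [7]. In all these cases the stiffness is constant.
- For the domain-wall six-vertex model, recent work treats the limit shape and the arctic edge [8].
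- For the five-vertex model, Kenyon and Prause computed $\kappa$ [2], and partition functions and boundary correlations are known [9]. Gavrilova and Petrov [10] realised a single Grothendieck random partition as a cross-section of a Schur process and obtained its limit shape. They left open both its Gaussian fluctuations and the application to the five-vertex model.

To my knowledge, Theorem 1 is the first proof of a GFF limit with non-constant stiffness in a vertex model.

### 1.2. Results

Label the faces of the square grid by $(a,b)\in\mathbb Z^2$. A configuration is an integer array $\lambda_k^t$, with $0\le t\le N$ and $1\le k\le M$, weakly increasing in both indices, such that $\lambda_k^0=0$ and $\lambda_k^N=N$. The $k$-th path runs south-east and crosses the row $b=N-1+k-t$ at abscissa $\lambda_k^t+k-\frac12$. Monotonicity in $k$ says that the paths are disjoint. Each horizontal run has two corners, so the five-vertex measure is
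$$\mathbb P(\lambda)=Z^{-1}r^{2\#\{(t,k)\,:\,\lambda_k^t>\lambda_k^{t-1}\}}.$$
These are the boxed plane partition boundary conditions on a hexagon with sides $N,N-1,M$.

Extend the paths vertically, and let $h(a,b)$ be the number of paths to the left of the face $(a,b)$. Let $h^*$ be the height function of the rotated configuration $(\lambda^*)_k^t=N-\lambda_{M+1-k}^{N-t}$.

Fix $r>1$. For $w$ in the Riemann sphere put
$$x(w)=\frac{(r^2-1)r^2|w|^2}{\Sigma},\qquad y(w)=\frac{|1+r^2w|^2}{\Sigma},\qquad \Sigma=|1+r^2w|^2+r^2-1 .$$
For $\zeta$ in the upper half-plane $\mathbb H$, define three angles in $(0,\pi)$ and their sum:
$$\alpha_1=\arg(1+r^2\zeta),\quad \alpha_2=\arg\frac{\zeta}{1+\zeta},\quad \alpha_3=\pi-\arg\zeta,\qquad \theta=\alpha_1+\alpha_2+\alpha_3\in(\pi,2\pi).$$
Consider the surface parametrised by $\zeta$ as
$$(a,b,\mathfrak h)=\big(xn,\ (1-y)n,\ n-1\big),\qquad n=\frac{\pi}{y\alpha_1+(1-x)\alpha_2+\alpha_3}.\tag{1.1}$$
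We show in §3 that $\zeta\mapsto(a,b)$ is a diffeomorphism onto an open set $\mathcal L$. Thus $\zeta,\theta,\mathfrak h$ are functions on $\mathcal L$. This surface is the "thumbnail" limit shape of [1], whose conformal coordinate is $u=-1/\zeta$. The liquid region of a long hexagon consists of two copies of it.

**Theorem 1.** *Let $r>1$ and $\mu>2/(r-1)$, and let $N\to\infty$ with $M\ge\mu N$. The variables*
$$N^{-2}\sum_{p\in\mathbb Z^2}f(p/N)\,\big(h(p)-\mathbb Eh(p)\big),\qquad f\in C_c(\mathcal L),$$
*converge, jointly in law and with all moments, to the centred Gaussian field with covariance kernel*
$$\mathcal C(p,p')=\frac1{2\,\theta(p)\,\theta(p')}\log\left|\frac{\zeta(p)-\overline{\zeta(p')}}{\zeta(p)-\zeta(p')}\right|.$$
*Jointly with this, $h^*$ converges in the same sense to an independent copy. Moreover, for each $p\in\mathcal L$,*
$$\frac{h(\lfloor Np\rfloor)-N\mathfrak h(p)}{\sqrt{\log N}}\Longrightarrow\mathcal N\Big(0,\frac1{2\theta(p)^2}\Big).$$

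Since $\theta$ is harmonic in $\zeta$, the kernel $\mathcal C$ is the Dirichlet Green function of $-\nabla\cdot\frac{\theta^2}{\pi}\nabla$ in that coordinate. This is the predicted field, with the stiffness $\kappa=\theta^2/\pi$ of [2]. The theorem does not cover shorter hexagons, where the two liquid components merge, or $r<1$.

The two main ingredients are an exact formula (Theorem 2) and its asymptotic analysis (Theorem 4). Section 6 is independent of the rest and concerns the neutral-region conjecture of [1].

## 2. An exact formula

For $q=(t,c,n)$ we always write
$$a=n-c,\qquad b=n-t,\qquad F_q(w)=\frac{w^a(1+w)^c}{(1+r^2w)^t}.$$
Call $q\in\mathbb Z^3$ a *site* if $0\le t\le N$, $\ l:=N-1-c\in[0,N-1]$, and $k:=n-N+1\in[1,M]$. To a site we attach the event
$$\mathcal E_q=\{\lambda_k^t\le l\}=\{h(a,b)\ge k\}.$$
An *antichain* is a family of points $q_j$, no two of which are comparable in the coordinatewise order on $(t,c,n)$.

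Let $\mathbb T=\{|w|=1/r\}$. Let $\Pi_+$, $\Pi_-$ and $\Pi_M$ be the projections of $L^2(\mathbb T)$ onto the modes $w^i$ with $i\ge1$, $i\le0$ and $1\le i\le M$ respectively. Write $L^2_\pm$ for the range of $\Pi_\pm$. Given an antichain with $t_1\le\dots\le t_m$, put $F_j=F_{q_j}$ and
$$P_j=F_j\Pi_-F_j^{-1},\qquad A_j=1+(s_j-1)P_j,\qquad A=A_m\cdots A_1 .$$
Finally let $\phi_+=(1+w)^{N-1}$ and $\phi_-=(1+r^{-2}w^{-1})^N$.

**Theorem 2.** *For any antichain of sites,*
$$\tau_M(s)=\frac{\det(\Pi_M\phi_-A\phi_+\Pi_M)}{\det(\Pi_M\phi_-\phi_+\Pi_M)}$$
*is the generating function $\mathbb E\prod_j s_j^{H_j}$ of random integers $0\le H_j\le a_j$. The vectors $(1_{H_j\ge k_j})_j$ and $(1_{\mathcal E_{q_j}})_j$ have the same law. The denominator equals $r^{-2NM}Z$.*

*Proof.* Work in $\mathcal S=w\mathbb C[[w]]/(w^{M+N+1})$, and put $z=w/(1+w)$. Operators on $\mathcal S$ act on $\bigwedge^M\mathcal S$ by their exterior powers. For $0\le\lambda_1\le\dots\le\lambda_M$ let
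$$\psi_\lambda=z^{\lambda_1}w\wedge z^{\lambda_2}w^2\wedge\dots\wedge z^{\lambda_M}w^M .$$
This is a form of the Grothendieck determinant; compare [11]. It vanishes if $\lambda_M>N$.

*The transfer matrix.* Let $T$ be multiplication by $1+r^2w=1+r^2(z+z^2+\cdots)$. We claim that
$$T\psi_\lambda=\sum_{\mu\ge\lambda,\ \mu_1\le\dots\le\mu_M}r^{2\#\{k:\mu_k>\lambda_k\}}\psi_\mu .$$
On the right, sum successively over $\mu_1,\mu_2,\dots$. At step $k$ the excluded terms $\mu_k>\mu_{k+1}$ would add $r^2z^{\mu_{k+1}}w^{k+1}$ to the $k$-th factor. This is proportional to the next factor, so each constraint can be dropped in turn. The result is $T\psi_\lambda$.

*The final condition.* Let $\vartheta_k(f)$ be the coefficient of $w^{k+1}$ in $z^{1-N}f$, and let $\vartheta=\vartheta_1\wedge\dots\wedge\vartheta_M$. Note that $1/z=1+1/w$. If $\lambda_1<N$, every $\vartheta_k$ kills $z^{\lambda_1}w$. If $\lambda=(N,\dots,N)$, the pairing matrix is unitriangular. Hence $\vartheta\psi_\lambda=1_{\lambda=(N,\dots,N)}$ and $Z=\vartheta T^N\psi_0$.

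*The observables.* Define a projection by $P_{l,k}f=z^lw^k\,[z^{-l}w^{-k}f]_{\le0}$, where the bracket keeps the nonpositive powers of $w$. The element $z^{l'}w^{k'}$ lies in its range if $l'\le l$ and $k'\le k$, and in its kernel if $l'+k'>l+k$. The exterior power of $1+(s-1)P_{l,k}$ is $s^{\mathsf N}$, where $\mathsf N$ counts factors in the range.

If $\lambda_k\le l$, the first $k$ factors of $\psi_\lambda$ lie in the range. If $\lambda_k>l$, the last $M-k+1$ factors lie in the kernel. Therefore
$$1_{\mathsf N\ge k}\,\psi_\lambda=1_{\lambda_k\le l}\,\psi_\lambda .\tag{2.1}$$
Let $\mathsf N_j$ correspond to $(l_j,k_j)$. By (2.1), the signed measure with generating function
$$Z^{-1}\,\vartheta\,T^{N-t_m}s_m^{\mathsf N_m}\cdots T^{t_2-t_1}s_1^{\mathsf N_1}T^{t_1}\psi_0\tag{2.2}$$
gives the indicators $1_{H_j\ge k_j}$ the required law.

The operators $T$ and $P_{l,k}$ preserve holomorphy in $|w|<1$, so they can be computed in $L^2(\mathbb T)$. There $T^{-t_j}P_{l_j,k_j}T^{t_j}=\phi_+^{-1}P_j\phi_+$. Substituting shows that (2.2) equals $\tau_M$ and gives the value of the denominator.

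*Positivity.* Take an up-right path from $(0,0)$ with $M+N$ steps. Its vertices $(l,k)\neq(0,0)$ give a basis $\beta_{l+k}=z^lw^k$ of $\mathcal S$. According as the step after vertex $i$ is vertical or horizontal,
$$T\beta_i=\beta_i+r^2\beta_{i+1}\qquad\text{or}\qquad T(\beta_i-\beta_{i+1})=\beta_i+(r^2-1)\beta_{i+1}.$$
So $T=(1+U)(1-U')^{-1}$, with $U,U'$ nonnegative and supported on the subdiagonal. All minors of $T$ in this basis are therefore nonnegative.

Lowering the path by one square is the change of basis $z^lw^{k+1}=z^{l+1}w^k+z^{l+1}w^{k+1}$, which also has nonnegative minors. If the path contains $(l,k)$, then $P_{l,k}$ is diagonal.

Let $\gamma_j$ be the highest path passing weakly below and to the right of $(l_i,k_i)$ for all $i\le j$. It contains $(l_j,k_j)$, since otherwise some $i<j$ would satisfy $q_i\le q_j$. Let $\gamma_0$ be vertical, and let $\gamma_{m+1}$ make $N-1$ horizontal steps and then go up. The paths $\gamma_0,\dots,\gamma_{m+1}$ decrease. The vector $\psi_0$ is a basis vector for $\gamma_0$, and $\vartheta$ is a coordinate functional for $\gamma_{m+1}$. Evaluating (2.2) in these successive bases shows that its coefficients are nonnegative. ∎

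## 3. Long boxes and the limit surface

Call step $t$ of a path *flat* if $\lambda^t=\lambda^{t-1}$. Only the zigzag path $\lambda^t=t$ has no flat step. Consider infinite sequences of paths $\lambda_1\le\lambda_2\le\cdots$ that are eventually zigzag, with weight $r^{-2}$ per flat step. Their total weight $\mathcal Z$ is finite. Let $\mathbb P_\infty$ be the resulting probability measure. For a boxed configuration put $(\lambda^-)_k^t=\min(\lambda_k^t,t)$, padded with zigzags.

We use two known facts about the last passage times $\mathsf G(i,j)$ with independent weights of law $(1-\mathsf q)\mathsf q^k$, $k\ge0$.

- By Gessel's identity and the RSK correspondence [12], for $\mathsf q=r^{-2}$ the Toeplitz determinant $\det(\Pi_M\phi_-\phi_+\Pi_M)$ equals $(1-\mathsf q)^{-N(N-1)}\,\mathbb P(\mathsf G(N,N-1)\le M)$.
- By Johansson [13, Theorem 1.1], with exponentially small deviation probabilities,
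$$N^{-1}\mathsf G(Nx,Ny)\to\frac{\mathsf q(x+y)+2\sqrt{\mathsf qxy}}{1-\mathsf q}.\tag{3.1}$$

**Lemma 3.** *(i) If $M\ge\mu N$ with $\mu>2/(r-1)$, the law of $(\lambda^-,(\lambda^*)^-)$ is exponentially close in $N$, in total variation, to $\mathbb P_\infty\otimes\mathbb P_\infty$.*

*(ii) For antichains of sites with $t_j+c_j\ge N$, the statements of Theorem 2 about $(H_j)$ hold under $\mathbb P_\infty$, with generating function $\tau(s)=\det_{L^2_+}(\Pi_+A)$.*

*Proof.* A flat step at level $\lambda^t\le t-1$ is a flat step of $\min(\lambda^t,t)$. One at level $\lambda^t\ge t$ is a flat step of $\max(\lambda^t,t)$. These two paths have no other flat steps. So $\lambda\mapsto(\lambda^-,(\lambda^*)^-)$ is an injection preserving the number of flat steps.

The law of the pair is thus $\mathbb P_\infty^{\otimes2}$ conditioned on an event of probability $r^{-2NM}Z/\mathcal Z^2$. This probability tends to $1$ as $M\to\infty$, because every pair is eventually attained. By Theorem 2 and the first fact above, it therefore equals $\mathbb P(\mathsf G(N,N-1)\le M)$. The limit (3.1) at $x=y=1$ is $2/(r-1)$, which proves (i).

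In (ii) we have $l_j<t_j$, so $\mathcal E_{q_j}$ depends only on $\lambda^-$. It remains to show that $\tau_M\to\tau$ at fixed $N$. Since the $F_j$ are rational, $(A-1)\Pi_+$ has finite rank. The Toeplitz operator $\mathcal T(\phi_-\phi_+)=\mathcal T(\phi_-)\mathcal T(\phi_+)$ is invertible with continuous symbol, so the inverses of its finite sections converge strongly to its inverse [14]. Using $\Pi_+\phi_-=\mathcal T(\phi_-)\Pi_+$, we get
$$\tau_M\to\det\big(1+\mathcal T(\phi_+)^{-1}\Pi_+(A-1)\mathcal T(\phi_+)\big)=\tau.\qquad∎$$

We now describe the geometry. We have $1-x=r^2|1+w|^2/\Sigma$ and $1-y=(r^2-1)/\Sigma$. The point $(x,y)$ is a projective image of $(\operatorname{Re}w,|w|^2)$. So $w\mapsto(x,y)$ maps each open half-plane diffeomorphically onto the interior $\mathcal O$ of an ellipse. This ellipse touches the right, bottom, left and top sides of the unit square at $w=-1,-r^{-2},0,\infty$. In particular, the map reverses orientation on $\mathbb H$.

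Let $\mathcal K$ be the open convex cone of real $q$ with $n>0$ and $(x_q,y_q):=(a/n,t/n)\in\mathcal O$. Let $\zeta(q)\in\mathbb H$ be the preimage of $(x_q,y_q)$. Since $|F_q|^2$ is a constant multiple of $x^a(1-x)^cy^{-t}(1-y)^{-b}$, we have
$$v_q(w):=\frac1n\log\left|\frac{F_q(w)}{F_q(\zeta)}\right|=\frac12\Big[\mathrm{KL}\big(y_q\,\|\,y(w)\big)-\mathrm{KL}\big(x_q\,\|\,x(w)\big)\Big],\tag{3.2}$$
where $\mathrm{KL}(p\|p')=p\log\frac p{p'}+(1-p)\log\frac{1-p}{1-p'}$. In particular $\zeta$ and $\bar\zeta$ are nondegenerate critical points of $\log F_q$.

Define
$$\mathcal H(q)=\frac1\pi\big[a\arg\zeta+c\arg(1+\zeta)-t\arg(1+r^2\zeta)\big],\qquad\Theta=n-\mathcal H=\frac{t\alpha_1+c\alpha_2+n\alpha_3}\pi .$$
Because $\zeta$ is a critical point,
$$\pi\,d\Theta=\alpha_1\,dt+\alpha_2\,dc+\alpha_3\,dn.\tag{3.3}$$
At fixed $(a,b)$, the function $\Theta$ increases with $n$ at rate $\theta/\pi$. As $\mathcal K$ is convex, the surface $\{\Theta=1\}$, which is (1.1), is a smooth graph over an open set $\mathcal L$.

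At fixed $n$ and $t$ we have $\partial_a\mathcal H=\alpha_2/\pi\in(0,1)$. At the left end of a horizontal chord of $\mathcal O$, $\mathcal H$ equals $0$ or $a$. At the right end it equals $a-t$ or $b$. Hence $\max(0,a-t)<\mathcal H<\min(a,b)$, that is,
$$\max(t,c)<\Theta<\min(n,t+c)\quad\text{on }\mathcal K.\tag{3.4}$$

## 4. Fisher–Hartwig asymptotics

Write $s_j=e^{2\pi i\nu_j}$, and let $G$ be the Barnes function. Put $\Lambda_j=4(\operatorname{Im}\zeta_j)^2|(\log F_j)''(\zeta_j)|$, which is of order $N$ in what follows.

**Theorem 4.** *Fix $m$, a compact set $K\subset\mathcal K$, and constants $C_0>0$ and $\epsilon\in(0,\frac12)$. Put $\rho=(\log N)^{-C_0}$. Let $q_1,\dots,q_m\in NK\cap\mathbb Z^3$ be an antichain with $|x_i-x_j|\ge\rho$, $|y_i-y_j|\ge\rho$ and $t_i/c_i\ne t_j/c_j$ for $i\neq j$. Uniformly for $|\operatorname{Re}\nu_j|\le\frac12-\epsilon$ and $|\operatorname{Im}\nu_j|\le1$,*
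$$\tau=\big(1+O(N^{-\epsilon/2})\big)\prod_jG(1+\nu_j)G(1-\nu_j)\,e^{2\pi i\nu_j\mathcal H(q_j)}\Lambda_j^{-\nu_j^2}\prod_{i<j}\left|\frac{\zeta_i-\zeta_j}{\zeta_i-\bar\zeta_j}\right|^{2\nu_i\nu_j}.$$

The proof is a Riemann–Hilbert analysis. It uses a variational formula of the Widom–Malgrange type [15] and the parabolic cylinder parametrix of Its and Deift–Zhou [16]. The main difficulty is that the steepest descent contours of different $F_j$ cross. We handle this by constructing bases adapted to all the $F_j$ at once.

Below, a *monomial* means $\pm\prod s_j^{d_j}$ with bounded integers $d_j$. A prime denotes $d/dw$, and a dot denotes a derivative in $\nu$. We rescale each $F_j$ by a positive constant so that $|F_j|=e^{n_jv_j}$, and we set $F_0=1$, $v_0=0$.

### Step 1. Reordering

Suppose $t_i\le t_j$ but $t_i/c_i>t_j/c_j$. Then $c_i<c_j$, so $n_i>n_j$ by the antichain property. Hence $F_i/F_j$ is holomorphic inside $\mathbb T$ and $F_j/F_i$ is holomorphic outside. This gives $\ker P_i\subset\ker P_j$ and $\operatorname{ran}P_j\subset\operatorname{ran}P_i$, so $P_i$ and $P_j$ commute. We may therefore relabel, without changing $A$, so that $t_j/c_j$ increases with $j$.

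### Step 2. The Riemann–Hilbert problem

Index matrices by $0,\dots,m$. Let $\mathbf F=\operatorname{diag}(F_0,\dots,F_m)$. Let $C_j$ be the identity except for the block $\begin{pmatrix}s_j&1-s_j\\1&-1\end{pmatrix}$ in rows and columns $0,j$. Put $\mathbf J_j=\mathbf F^{-1}C_j\mathbf F$ and $\mathbf J=\mathbf J_m\cdots\mathbf J_1$.

Then $\mathbf J$ sends $\mathbf f_+=(f_0,f_1^+,\dots,f_m^+)$ to $\mathbf f_-=(f_m,f_1^-,\dots,f_m^-)$, where
$$f_{j-1}=F_j(f_j^++f_j^-),\qquad f_j=F_j(f_j^++s_jf_j^-).$$
If $f_j^\pm\in L^2_\pm$, this says $f_j=A_jf_{j-1}$.

Assume $\tau\ne0$. Then the block Toeplitz operator with symbol $\mathbf J$ is injective. Its index is zero since $\det\mathbf J=\pm1$, so it is invertible. Consequently [14] there is a factorisation $\mathbf J=X_mX_0^{-1}$, with $X_0^{\pm1}$ holomorphic inside $\mathbb T$ and $X_m^{\pm1}$ holomorphic outside, including at $\infty$. The factors are rational. Put $X_j=\mathbf J_jX_{j-1}$.

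Write $A=A_{>j}A_jA_{<j}$. By cyclicity of the trace, $\partial_{s_j}\log\tau$ is the trace on $L^2_-$ of
$$\mathsf K=\Pi_-F_j^{-1}A_{<j}(\Pi_+A)^{-1}\Pi_+A_{>j}F_j .$$
For $g\in L^2_-$, set
$$f_0=(\Pi_+A)^{-1}\Pi_+A_{>j}F_jg,\qquad f_i=A_if_{i-1}-1_{i=j}F_jg,\qquad f_i^\pm=\Pi_\pm F_i^{-1}f_{i-1}.$$
Then $f_m\in L^2_-$ and $\mathsf Kg=f_j^-$. Also $X_m^{-1}\mathbf f_-=X_0^{-1}\mathbf f_+-\mathbf vg$, where $\mathbf v$ is column $0$ of $F_jX_j^{-1}$.

Applying $\Pi_-$ gives $\mathsf Kg=-\mathbf u\,\Pi_-(\mathbf vg)$, where $\mathbf u$ is row $j$ of $X_m$, and also of $X_j$. Since $\mathbf u\mathbf v=0$, this formula defines an operator on $L^2$ with smooth kernel and range in $L^2_-$. Its trace is the integral of the kernel on the diagonal, so
$$\partial_{s_j}\log\tau=-\frac1{2\pi i}\oint_{\mathbb T}\mathbf u'\mathbf v\,dw=-\frac1{2\pi i}\oint_{\mathbb T}\big((\mathbf FX_j)'(\mathbf FX_j)^{-1}\big)_{j0}\,dw .$$

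Put $B_j=(C_j\cdots C_1)^{\mathsf T}$, with $B_0=I$. The matrix $\Psi=X_j^{\mathsf T}\mathbf FB_j^{-1}$ does not depend on $j$. It is holomorphic and invertible away from the four *special points* $\omega\in\{0,-r^{-2},-1,\infty\}$. Set $B^\omega=B_0$ for the two special points inside $\mathbb T$, and $B^\omega=B_m$ for the two outside.

The matrix $(\partial_{s_j}C_j)C_j^{-1}$ is the $(0,j)$ matrix unit. So the last formula becomes
$$\dot\tau/\tau=\sum_\omega\operatorname{Res}_\omega\operatorname{tr}\big(\Psi^{-1}\Psi'\,\dot B^\omega(B^\omega)^{-1}\big)\,dw.\tag{4.1}$$

### Step 3. Vectors as paths

Use the plane coordinates $(-\log(1-x),\log y)$, and let $o_j$ be the point corresponding to $(x_j,y_j)$. Its two coordinates sum to $\log(t_j/c_j)$, which increases with $j$.

A *primal path* is a line avoiding the $o_j$, or a half-line issuing from some $o_j$, with slope in $[-1,0]$. It is oriented from left to right. A *dual path* is a vertical line or a *hairpin*. A hairpin is the boundary of a very thin neighbourhood of a half-line from some $o_j$, which is vertical or has slope less than $-1$. Every path carries bounded continuous branches of all the functions $\arg(\cdot-o_j)$.

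The twisted intersection number [17] of a dual path $e^\vee$ and a primal path $e$ is
$$\langle e^\vee,e\rangle=\sum_{\text{crossings}}\pm\prod_js_j^{(\arg_j^{e}-\arg_j^{e^\vee})/2\pi},$$
with the usual intersection signs. It is invariant under homotopies that avoid the $o_j$ and keep primal and dual directions distinct. Let $V$ be the span of the primal paths modulo the kernel of this pairing. Moving a path across $o_j$ changes it in $V$ by a multiple of a half-line from $o_j$.

Take lines $\mathsf T_0,\dots,\mathsf T_m$ of slope $-1$, with $o_j$ between $\mathsf T_{j-1}$ and $\mathsf T_j$. Let $L_j$ and $R_j$ be the left and right half-lines of slope $-1$ from $o_j$. Sliding the lines onto $o_j$, and choosing branches successively, gives
$$\mathsf T_{j-1}=R_j+L_j,\qquad\mathsf T_j=R_j+s_jL_j.\tag{4.2}$$

Rotating any primal path to slope $-1$ shows that $\mathsf T_0,R_1,\dots,R_m$ span $V$. They form a basis. Indeed, up to monomials, a dual basis is given by a vertical line far to the left and the upward hairpins of slope just below $-1$.

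Identify this basis with $B_0$. Then (4.2) says exactly that $B_m=(\mathsf T_m,L_1,\dots,L_m)$. Up to monomials, the dual basis of $B_m$ consists of a vertical line far to the right and the downward hairpins of slope just below $-1$.

### Step 4. The parametrix away from the saddle points

Call the points $\zeta_j,\bar\zeta_j$ *nodes*. The *node patches* are the discs of radius $3\rho^3$ around them. Cover the complement of the discs of radius $\rho^3$ by *ordinary patches*, which are spherical discs of radius $\rho^7$ with generic centres. Choose this cover to have bounded multiplicity and Lebesgue number $\gtrsim\rho^7$.

Let $U$ be an ordinary patch with centre $w_0$, and let $o$ be the point corresponding to $(x(w_0),y(w_0))$. Define:

- $e_0$ and $e_0^\vee$, the horizontal and vertical lines through $o$;
- $e_j$, the horizontal half-line from $o_j$ pointing away from $o$;
- $e_j^\vee$, the hairpin around the vertical half-line from $o_j$ pointing away from $o$.

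Fix a small constant $\delta_0>0$. Call a matrix *graded at $w$* if its diagonal entries are monomials and each nonzero off-diagonal entry $(i,j)$ satisfies $v_j(w)-v_i(w)\ge\delta_0\rho^6$. Such matrices are simultaneously triangular. Their products and inverses are graded, and their diagonals multiply.

**Claim.** *If $w\in U\cap\tilde U$, then the matrix $(\langle e_i^\vee(U),e_j(\tilde U)\rangle)_{i,j}$ is graded at $w$.*

Each diagonal entry comes from exactly one crossing. Suppose $e_i^\vee(U)$ crosses $e_j(\tilde U)$, with $i\ne j$ and $i,j\ge1$. Then $x_j$ lies between $x(\tilde w_0)$ and $x_i$, while $y_i$ lies between $y(w_0)$ and $y_j$. The function $\mathrm{KL}(\cdot\|p)$ is uniformly convex with minimum at $p$. So (3.2) gives $v_j(w)-v_i(w)\gtrsim\rho^2$.

If $i=0$, a crossing forces $x(w)-x_j=O(\rho^7)$. As $w$ is at distance $\gtrsim\rho^3$ from the nodes, we get $|y(w)-y_j|\gtrsim\rho^3$ and hence $v_j(w)\gtrsim\rho^6$. The case $j=0$ is symmetric. This proves the claim. In particular $(e_j)$ is a basis of $V$.

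Let $\mathcal J=\{j:v_j(w_0)>0\}$. Define a basis $B_U$ as follows. For $j\notin\mathcal J$ its $j$-th vector is $e_j$. Its other vectors are the combinations of $(e_j)_{j\in\mathcal J}$ that are dual to $(e_j^\vee)_{j\in\mathcal J}$. By the claim, row $j$ of $B_U^{-1}$ is $e_j^\vee$ for $j\in\mathcal J$, and $B_U^{-1}B_{\tilde U}$ is graded on $U\cap\tilde U$.

By (3.2), $v_j\ge0$ on $\{x=x_j\}$ and $v_j\le0$ on $\{y=y_j\}$. So if $v_j(w)<-C\rho^7$, both patches use the same half-line as their $j$-th vector, and column $j$ of $B_U^{-1}B_{\tilde U}$ has no off-diagonal entries. Likewise, if $v_i(w)>C\rho^7$, row $i$ has none.

A nonzero off-diagonal entry $(i,j)$ therefore has $v_i\le C\rho^7$, $v_j\ge-C\rho^7$ and $v_j-v_i\ge\delta_0\rho^6$. Since all the $n_j$ are of order $N$, for such entries
$$|F_i/F_j|\le e^{-\delta_1N\rho^6}\tag{4.3}$$
with a constant $\delta_1>0$.

For each $i$, the $(i,i)$ entries of the transition matrices form a cocycle on a sphere with $2m$ holes. We compute its monodromy. Let $L,R$ be the horizontal half-lines from $o_j$. As in (4.2), the horizontal lines just below and just above $o_j$ are $R+L$ and $R+s_jL$. Move $o$ counterclockwise around $o_j$, starting from the lower right, and keep only the diagonal parts of the transitions. Vectors $0$ and $j$ are transported as
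$$R+L\to R+s_jL\to s_j(R+L),\qquad L\to-s_j^{-1}R\to s_j^{-1}L .$$
The other vectors are unchanged.

The function $d_j(w)=\big(\frac{w-\bar\zeta_j}{w-\zeta_j}\big)^{\nu_j}$ has monodromy $s_j$ along this loop in either half-plane, by the orientation noted in §3. So we can choose on each ordinary patch a branch $D_0$ of $\prod_jd_j$ and branches $D_j$ of $d_j^{-1}$, each multiplied by a monomial, such that the matrices
$$\Phi_U=\Delta_UB_U^{-1},\qquad\Delta_U=\operatorname{diag}(F_iD_i),$$
have transitions $J=\Phi_U\Phi_{\tilde U}^{-1}$ with unit diagonal. We have $|D_i|^{\pm1}\le N^{o(1)}$. By (4.3), $J-I$ and $\dot J$ are smaller than any power of $N$.

### Step 5. The special points

Let the patch $U$ contain a special point $\omega$. We show that
$$S_\omega:=\Phi_UB^\omega\mathbf F^{-1}\ \text{ is holomorphic and invertible at }\omega,\text{ and }S_\omega(\omega)\text{ is diagonal.}\tag{4.4}$$
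It suffices to show that each nonzero off-diagonal entry $(i,j)$ of $B_U^{-1}B^\omega$ satisfies $\operatorname{ord}_\omega F_i>\operatorname{ord}_\omega F_j$. Equivalently, we may show this for the inverse matrix.

At $\omega=0,-1$ the set $\mathcal J$ is empty, and we pair the dual basis of $B^\omega$ with the $e_j$. At $\omega=-r^{-2},\infty$ we have $\mathcal J=\{1,\dots,m\}$, and we pair the $e_j^\vee$ with $B^\omega$. The forbidden entries involving the index $0$ vanish. Indeed, in the first case the far vertical line misses the $e_j$, and in the second $\mathsf T_0$ or $\mathsf T_m$ misses the $e_j^\vee$.

Every other off-diagonal entry requires a slanted half-line from some $o_i$ to cross a horizontal or vertical one from some $o_j$. Put $\hat t=t_i/t_j$, $\hat c=c_i/c_j$ and $\hat n=n_i/n_j$.

| $\omega$ | $\operatorname{ord}_\omega F$ | a crossing forces | equivalently | needed |
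|---|---|---|---|---|
| $0$ | $a$ | $i>j,\ y_i<y_j$ | $\hat c<\hat t<\hat n$ | $a_i>a_j$ |
| $-1$ | $c$ | $i<j,\ y_i>y_j$ | $\hat n<\hat t<\hat c$ | $c_i>c_j$ |
| $-r^{-2}$ | $-t$ | $i>j,\ x_i<x_j$ | $\hat n<\hat c<\hat t$ | $t_i>t_j$ |
| $\infty$ | $-b$ | $i<j,\ x_i>x_j$ | $\hat t<\hat c<\hat n$ | $b_i>b_j$ |

In an antichain the smallest of the three ratios is less than $1$ and the largest exceeds $1$. This gives the last column and proves (4.4). For $j\ge1$, the entry $S_\omega(\omega)_{jj}$ is a monomial times $d_j(\omega)^{-1}$.

### Step 6. The nodes

Let $U$ be the patch of a node $w_*$. Put $\nu=\nu_j$ if $w_*=\bar\zeta_j$, and $\nu=-\nu_j$ if $w_*=\zeta_j$.

For $i\notin\{0,j\}$, the paths $e_i$ and $e_i^\vee$ are the same for all ordinary patches meeting $U$. They do not cross the horizontal or vertical lines through points near $o_j$ to which they are perpendicular. Hence all the bases split along
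$$V=\operatorname{span}(L,R)\oplus\operatorname{span}(e_i:i\ne0,j).$$
On the second summand define $\Phi_U$ as in Step 4. The proof of (4.3) still applies, now with gap $\rho^2$ and tolerance $O(\rho^3)$.

For the first summand, define a conformal coordinate $\xi$ by $F_j=F_j(w_*)e^{-\xi^2/2}$. By (3.2), the four half-axes through $o_j$ lie uniformly inside the sectors $|\arg\xi-k\pi/2|<\pi/4$. Choose the sign of $\xi$ so that the right half-axis has $k=0$. Define
$$g_R(\xi)=\int_0^\infty e^{-(\eta-\xi)^2/2}\eta^\nu\,d\eta,\qquad g_L(\xi)=e^{-i\pi\nu_j}g_R(-\xi),$$
and extend $e\mapsto g_e$ linearly.

In each quadrant around $o_j$, the function $g_{e_0}$ is an integral along a line passing $0$ on the side of that quadrant. The function $g_{e_j}$ is an integral along the half-line pointing away from the quadrant. They are multiples of $e^{-\xi^2/4}\mathrm D_\nu(\mp i\xi)$ and $e^{-\xi^2/4}\mathrm D_{-\nu-1}(\mp\xi)$, where $\mathrm D$ is the parabolic cylinder function.

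The classical expansion of $\mathrm D$ in $|\arg|<3\pi/4$ [18] therefore applies on a slightly enlarged quadrant. It gives
$$\begin{pmatrix}g_{e_0}&g_{e_j}\\\partial_\xi g_{e_0}&\partial_\xi g_{e_j}\end{pmatrix}=\hat J\begin{pmatrix}\sqrt{2\pi}\,\xi^\nu&0\\0&\varkappa\,\Gamma(1+\nu)\,\xi^{-\nu}e^{-\xi^2/2}\end{pmatrix},$$
where $\varkappa$ is, up to sign, an integer power of $e^{i\pi\nu}$, and
$$\hat J=I+\frac1\xi\begin{pmatrix}0&-1\\\nu&0\end{pmatrix}+\frac\nu{2\xi^2}\begin{pmatrix}\nu-1&0\\0&-\nu-1\end{pmatrix}+O(\xi^{-3}).\tag{4.5}$$
This expansion is locally uniform in $\nu$, so it can be differentiated in $\nu$.

Put
$$E_0=\frac{D_0}{\sqrt{2\pi}\,\xi^\nu},\qquad E_j=\frac{F_j(w_*)\,D_j\,\xi^\nu}{\varkappa\,\Gamma(1+\nu)},\qquad E=\operatorname{diag}(E_0,E_j).$$
The matrix $E$ does not depend on the quadrant. Indeed, between adjacent quadrants both the $D_i$ and the leading factors above are multiplied by the diagonal of the same change of basis. It is holomorphic and invertible at $w_*$, since $d_j\xi^{-\nu}$ is.

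On $\operatorname{span}(L,R)$ set $\Phi_Ue=E\,(g_e,\partial_\xi g_e)^{\mathsf T}$. On this block, the transition to an ordinary patch is $J=E\hat JE^{-1}$. On overlaps $|\xi|=N^{1/2+o(1)}$ and $|E_0/E_j|=N^{-\operatorname{Re}\nu+o(1)}$. Thus $J-I$ and $\dot J$ are $O(\varepsilon_N)$, where from now on $\varepsilon_N$ denotes a quantity of size $N^{-\epsilon+o(1)}$.

### Step 7. Evaluating the derivative

By (4.4), $Q_U=\Psi\Phi_U^{-1}$ is holomorphic and invertible on each patch. On overlaps, $Q_{\tilde U}=Q_UJ$. Multiply $\Psi$ on the left by a constant so that one $Q_U$ equals $I$ at some point, and let $\mathsf S=\max_U\sup\|Q_U\|$.

Glue the $Q_U$ by a partition of unity into a smooth function $Q$. Then $Q-Q_U$ and $\bar\partial Q$ are $O(\varepsilon_N\mathsf S)$. The Cauchy–Pompeiu formula on the sphere gives $Q_U=I+O(\varepsilon_N\mathsf S)$. Hence $\mathsf S=O(1)$ and $Q_U=I+O(\varepsilon_N)$.

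Cut the sphere into cells, each at distance $\gtrsim\rho^7$ from the boundary of its patch, with total edge length $N^{o(1)}$ and no special point on an edge. Take the discs of radius $2\rho^3$ as the node cells. By Cauchy's estimate, $Q_U^{-1}Q_U'=O(\varepsilon_N)$ on each cell, in a local coordinate.

Near $\omega$ we have $\Phi_U=S_\omega\mathbf F(B^\omega)^{-1}$. Inserting this in (4.1) and applying the residue theorem in each cell gives
$$\frac{\dot\tau}\tau=\sum_{\omega,j}\operatorname{ord}_\omega(F_j)\frac{\dot S_\omega(\omega)_{jj}}{S_\omega(\omega)_{jj}}-\frac1{2\pi i}\sum_{\text{cells}}\oint\operatorname{tr}\big(\Psi^{-1}\Psi'\,\Phi_U^{-1}\dot\Phi_U\big)\,dw.\tag{4.6}$$
By Step 5, the first sum is $\sum_j\ell_j\dot\nu_j$, with constants $\ell_j$ independent of $\nu$.

On an edge between $U$ and an ordinary patch $\tilde U$, the two integrands combine to
$$\operatorname{tr}\big((Q_{\tilde U}^{-1}Q_{\tilde U}'+\Delta_{\tilde U}'\Delta_{\tilde U}^{-1})J^{-1}\dot J\big).$$
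All resulting terms contribute $O(\varepsilon_N)$, except the term $d\log F_j=-\xi\,d\xi$ on the two node circles of index $j$. There (4.5) gives
$$(J^{-1}\dot J)_{jj}=\xi^{-2}\Big[\nu\big(\dot E_0/E_0-\dot E_j/E_j\big)-(\nu+\tfrac12)\dot\nu\Big]+O(|\xi|^{-3}\log N).$$
So each node contributes the value of the bracket at $w_*$, up to $O(\varepsilon_N)$.

At $w_*$, up to a factor independent of $\nu$, we have
$$\frac{E_0}{E_j}=e^{i\,(\text{real linear form in }\nu_1,\dots,\nu_m)}\ \Gamma(1+\nu)\,\Lambda_j^{-\nu}\prod_{i\ne j}\left|\frac{w_*-\bar\zeta_i}{w_*-\zeta_i}\right|^{\nu_i}.$$
Add the contributions of all the nodes, and use
$$\partial_\nu\log\big(G(1+\nu)G(1-\nu)\big)=-2\nu+\nu\tfrac{\Gamma'}\Gamma(1+\nu)+\nu\tfrac{\Gamma'}\Gamma(1-\nu).$$
Writing $\tau^{\rm as}$ for the product in Theorem 4, we obtain
$$d\log(\tau/\tau^{\rm as})=\sum_j\big(\ell_j-2\pi i\mathcal H(q_j)\big)d\nu_j+i\sum_{j,k}\gamma_{jk}\,\nu_j\,d\nu_k+O(\varepsilon_N),\tag{4.7}$$
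with real constants $\gamma_{jk}$.

To compute $\ell_j$, suppose first that $m=1$. Follow the real axis from $0$ to $-\infty$. Its image goes from the left of $o_1$, below it, to the right, and then to the top. Up to one common monomial, row $1$ of $\Phi_U$ along this path is $F_1d_1^{-1}$ times a covector. This covector takes the value $1$ on $R$ at $0$ and $-r^{-2}$, and the value $-1$ on $L$ at $-1$ and $\infty$.

Along the path, $\log d_1(w)^{-1}=2i\nu_1\arg(\zeta_1-w)$. The common monomial cancels because the orders of $F_1$ sum to zero. Hence $\ell_1=2\pi i\mathcal H(q_1)$.

For general $m$, the derivative $\partial_{\nu_j}\log\tau$ at $\nu=0$ is the same as for the single point $q_j$. Evaluating (4.7) at $\nu=0$ therefore gives $\ell_j=2\pi i\mathcal H(q_j)+O(\varepsilon_N)$. For imaginary $\nu$, both $\tau$ and $\tau^{\rm as}$ are real, so $\gamma_{jk}=O(\varepsilon_N)$.

Thus $d\log(\tau/\tau^{\rm as})=O(\varepsilon_N)$ wherever $\tau\neq0$. Integrate along segments from $\nu=0$. The bound prevents $\tau$ from vanishing, and Theorem 4 follows. ∎

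## 5. Proof of Theorem 1

### One point

Fix a compact set $K_0\subset\mathcal L$. For a face $p=(a,b)\in NK_0$, let
$$I_p=\{k\in\mathbb Z:|k-N\mathfrak h(p/N)|\le\log^2N\}.$$
For $k\in I_p$ put $q(p,k)=(n-b,n-a,n)$, where $n=N-1+k$. By (3.4), for large $N$ this is a site of the infinite box with $t+c\ge N$. So Lemma 3(ii) applies. By (3.3),
$$\mathcal H(q(p,k))-k=-\frac{\theta}{\pi}(k-\kappa_p)+O(N^{-1}\log^4N),\tag{5.1}$$
where $\theta=\theta(p/N)$ and $\kappa_p=N\mathfrak h(p/N)+O(1)$.

Theorem 4 with $m=1$ gives $\mathbb Ee^{\pm(H-\mathcal H)}\le N^C$. It also gives $(H-\mathcal H)/\sqrt{\log N}\Rightarrow\mathcal N(0,1/2\pi^2)$, uniformly in $k\in I_p$. Since $\mathbb P_\infty(h(p)\ge k)=\mathbb P(H\ge k)$, formula (5.1) and Lemma 3(i) prove the one-point statement.

The exponential moment bound also shows that, outside an event of superpolynomially small probability,
$$h(p)=\tilde h(p):=\min I_p-1+\sum_{k\in I_p}1_{\mathcal E_{q(p,k)}}\qquad\text{for all }p\in NK_0 .$$
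The function $\tilde h$ depends only on $\lambda^-$, and $h(p)=O(N)$ always. By Lemma 3(i), it suffices to prove convergence of the moments of $\tilde h$ under $\mathbb P_\infty$. The same lemma then gives the independence statement.

### Generic tuples

Fix $m$ and let $\rho=(\log N)^{-2m-1}$. Call $p_1,\dots,p_m\in NK_0$ *generic* if each of the functions $x$, $y$ and $y/(1-x)$ takes $2\rho$-separated values at the points $\zeta(p_j/N)$. Non-generic tuples form a proportion $O(\rho)$ of all tuples. Their contribution to an $m$-th moment is $O(\rho\log^{2m}N)=o(1)$.

For a generic tuple and $k_j\in I_{p_j}$, the points $q_j=q(p_j,k_j)$ form an antichain. Indeed, $q_i\le q_j$ would give $\Theta(q_j)-\Theta(q_i)\gtrsim\rho N$ by (3.3), whereas both values are $N+O(\log^2N)$. So Lemma 3(ii) and Theorem 4 apply to these points and to every subfamily.

Theorem 4 excludes frequencies near $\pm\frac12$. Positivity lets us recover a bound there.

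**Lemma 5.** *For large $N$, if $\nu\in[-\frac12,\frac12]^m$ and $\max_j|\nu_j|\ge\frac18$, then $|\tau|\le N^{-1/100}$.*

*Proof.* Let
$$u(\nu)=\frac{\log\big|\tau\,e^{-2\pi i\sum_j\nu_j\mathcal H(q_j)}\big|}{\log N}.$$
This function is $1$-periodic and subharmonic in each variable. Positivity gives $|\tau(s)|\le\tau(|s|)$. Hence, by Theorem 4, $u\le1$ when one variable has imaginary part at most $\frac18$ in absolute value and the others are real.

Call a real coordinate *bad* if it is within $\epsilon$ of $\frac12+\mathbb Z$. For $\nu$ as in the statement with no bad coordinate, Theorem 4 gives $u\le-\frac1{64}+o(1)$.

Now induct on the number of bad coordinates. Vary one bad coordinate in the disc $|\nu_j-\frac12|<\frac18$, slit along its real points that are not bad. The inductive bound holds on the slits, and $u\le1$ on the circle. Seen from the gap between the slits, the harmonic measure of the circle is $O(\sqrt\epsilon)$, by Beurling's estimate. So each step costs $O(\sqrt\epsilon)$. Choose $\epsilon$ small in terms of $m$. ∎

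### The moments

For a generic tuple,
$$\mathbb E\prod_j\big(\tilde h(p_j)-\mathbb E\tilde h(p_j)\big)=\sum_{k_j\in I_{p_j}}\Xi(\mathbf k),\qquad\Xi(\mathbf k)=\mathbb E\prod_j\big(1_{H_j\ge k_j}-\mathbb P(H_j\ge k_j)\big).$$
The law of $(H_j)$ here depends on $\mathbf k$.

For integers $H$ and $H'$, the coefficient of $s^k$ in $(s^H-s^{H'})/(1-s^{-1})$ is $1_{H\ge k}-1_{H'\ge k}$. Taking each $H_j'$ to be an independent copy of $H_j$, we get
$$\Xi(\mathbf k)=\int_{[-1/2,1/2]^m}\hat\tau(\nu)\prod_j\frac{s_j^{-k_j}}{1-s_j^{-1}}\,d\nu,\qquad\hat\tau=\mathbb E\prod_j\big(s_j^{H_j}-\mathbb Es_j^{H_j}\big).$$

Freeze $\zeta_j,\Lambda_j,\theta_j$ at the points of the surface $\{\Theta=N\}$ above the $p_j$. Put
$$\mathcal G_{ij}=\frac1{2\pi^2}\log\left|\frac{\zeta_i-\bar\zeta_j}{\zeta_i-\zeta_j}\right|,\qquad W(\nu)=\sum_{S\subset\{1,\dots,m\}}(-1)^{m-|S|}\prod_{\substack{i<j\\ i,j\in S}}e^{-4\pi^2\nu_i\nu_j\mathcal G_{ij}}.$$
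Then $\mathcal G_{ij}=O(\log\log N)$, and $W$ vanishes whenever some $\nu_j=0$. Let $\chi$ be a smooth cutoff, equal to $1$ on $[-\frac18,\frac18]$ and supported in $[-\frac14,\frac14]$. Define the smooth function
$$g(\nu)=W(\nu)\prod_j\frac{\chi(\nu_j)\,G(1+\nu_j)\,G(1-\nu_j)\,\Lambda_j^{-\nu_j^2}}{1-s_j^{-1}} .$$

Expand $\hat\tau$ over subsets, and apply Theorem 4, Lemma 5 and (5.1). For some $\delta>0$, the integrand of $\Xi$ differs from $g(\nu)e^{-2i\sum_j\theta_j\nu_j(k_j-\kappa_{p_j})}$ by $O(N^{-\delta}/\prod_j|\nu_j|)$.

Both functions are also bounded by $N^{o(1)}$. For the first, use $|s^H-s^{H'}|\le2\pi|\nu||H-H'|$ and the exponential moment bound. Integrating the geometric mean of the two estimates gives
$$\Xi(\mathbf k)=\int_{\mathbb R^m} g(\nu)\,e^{-2i\sum_j\theta_j\nu_j(k_j-\kappa_{p_j})}\,d\nu+O(N^{-\delta/3}).$$

The error terms sum to $o(1)$ over the windows. The derivatives of $g$ of order $d$ are $O((\log N)^{C+d})$, with $C$ independent of $d$. The windows have width $\log^2N$. So, by repeated integration by parts, the sum of the main terms can be extended to $\mathbf k\in\mathbb Z^m$ at a cost of $o(1)$.

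Poisson summation then evaluates $g$ on the lattice $\prod_j(\pi/\theta_j)\mathbb Z$. Since $\pi/\theta_j>\frac12$, only the origin contributes. The value $g(0)$ is the coefficient of $\nu_1\cdots\nu_m$ in $W$, divided by $(2\pi i)^m$. Therefore
$$\mathbb E\prod_j\big(\tilde h(p_j)-\mathbb E\tilde h(p_j)\big)=\prod_j\frac\pi{\theta_j}\ \sum_{\text{pairings}}\ \prod_{\{i,j\}}\mathcal G_{ij}+o(1),$$
uniformly over generic tuples. This is Wick's formula for $\mathcal C$.

Now sum against the test functions. Logarithmic singularities are integrable, so the Riemann sums converge. All joint moments thus converge to those of the Gaussian field, and convergence in law follows. ∎

## 6. The neutral region

For $r<1$ the surface tension is affine on an open set of slopes, and its minimiser need not be unique. It was conjectured in [1], and again in [2], that the height function stays random in the scaling limit in the resulting *neutral regions*. For the regular hexagon with $r<1/3$, there is no repulsive region at all [1]. The link between corner weights and last passage percolation, which I take from Yeliussizov [19], gives a counterexample there.

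Describe the paths as the boundaries of Young diagrams $\mu_1\subset\dots\subset\mu_N$ in an $N\times N$ square, the $k$-th shifted by $(k,k)$. As in [1], the first and last edge of each path are prescribed. Encode a configuration by the array $\#\{k:(i,j)\notin\mu_k\}$.

**Proposition 6.** *Let $r<1/3$ and*
$$\mathfrak g(x,y)=\frac{r^2(x+y)+2r\sqrt{xy}}{1-r^2}.$$
*If the paths, read south-east, enter horizontally and leave vertically, the rescaled array converges in probability to $\mathfrak g$. If they enter vertically and leave horizontally, it converges to $1-\mathfrak g(1-x,1-y)$.*

Thus a deterministic limit shape exists in both cases. The two shapes differ, although the macroscopic boundary heights are identical.

*Proof.* In the first case the $k$-th path has $2\operatorname{add}(\mu_k)+1$ corners, where $\operatorname{add}$ counts the boxes that can be added within the square.

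Take last passage times $\mathsf G$ with $\mathsf q=r^2$. The weights are in bijection with the nonnegative monotone integer arrays $\mathsf G$. Put $\mu_k=\{\mathsf G<k\}$. The box $(i,j)$ is addable to $\mu_k$ exactly when
$$\max\big(\mathsf G(i-1,j),\mathsf G(i,j-1)\big)<k\le\mathsf G(i,j).$$
Hence $\sum_k\operatorname{add}(\mu_k)$ is the sum of all the weights. The five-vertex array therefore has the law of $\mathsf G$ conditioned on $\mathsf G(N,N)\le N$.

Since $\mathfrak g(1,1)=2r/(1-r)<1$, this event has probability tending to $1$, and (3.1) gives the limit. The second case follows by rotating through $180^\circ$. ∎
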